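\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\reals}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Sublevel sets for the mixed derivative]{The sharp sublevel set estimate for the mixed derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a function on the unit square with $\partial_x\partial_yu\ge1$ satisfies $|\{|u|\le\eps\}|\le C\eps^{1/2}$, where $C$ is an absolute constant. This removes the logarithm from the 1999 estimate of Carbery-Christ-Wright \cite{CCW} and is best possible. We first treat a single scale, and then sum over scales and aspect ratios following an idea of Dodson-Marzuola-Pausader-Spirn \cite{DMPS}. The same bound holds, in a refined form, for the $L^2$ norm of the associated operator.
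\end{abstract}

\maketitle

\section{Introduction}

We study real functions $u\in C^2(I\times J)$, where $I$ and $J$ are intervals, about which we know only that
\begin{equation}\label{Mixed}
\partial_x\partial_yu\ge1.
\end{equation}
Our concern is the size of their sublevel sets and of the corresponding operators,
\begin{equation}\label{Sublevel}
E_\eps=\{(x,y):|u(x,y)|\le\eps\},\qquad S_\eps f(y)=\int_I\mathbf{1}_{E_\eps}(x,y)f(x)\,dx.
\end{equation}
This is the basic case of the multidimensional van der Corput theory of Carbery-Christ-Wright \cite{CCW}, in which constants may not depend on upper bounds for $u$ or its derivatives. For $I=J=[0,1]$ and $0<\eps\le1/2$, they proved that
\begin{equation}\label{CCWbound}
|E_\eps|\le\Vert S_\eps\Vert_{L^2\to L^2}\le C\big(\eps\log(1/\eps)\big)^{\frac12},
\end{equation}
and left open whether the logarithm is needed; see also the survey \cite{CW}.

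We prove that it is not. For arbitrary intervals $I,J$ and all $\eps>0$,
\begin{equation}\label{Main}
\Vert S_\eps\Vert_{L^2(I)\to L^2(J)}\le C\eps^{\frac12},\qquad\text{and hence}\qquad|E_\eps|\le C\big(\eps|I||J|\big)^{\frac12},
\end{equation}
with $C$ absolute. The function $u=\frac12(x+y-1)^2$ on the unit square shows that both bounds are sharp. We also show that the operator norm can be comparable to $\eps^{1/2}$ only if a single rectangle $R$ with sides parallel to the axes accounts for it: for some absolute $c>0$,
\begin{equation}\label{MainRefined}
\Vert S_\eps\Vert_{L^2(I)\to L^2(J)}\le C\eps^{\frac{1-c}{2}}\Big(\sup_R|R|^{-\frac12}|E_\eps\cap R|\Big)^{c}.
\end{equation}
Both statements are contained in Theorem \ref{MainThm}.

Bounds without a logarithm were known under further hypotheses. For $u=xy+\alpha(x)+\beta(y)$ one can use Plancherel's theorem, and for polynomials one has \eqref{Main} with a constant that depends on the degree, see \cite{CC W,PSS}. The proof of \eqref{CCWbound} uses only that a rectangle with its four corners in $E_\eps$ has area at most $4\eps$. This led to the question, posed in \cite{CCW} and known as Carbery's rectangle problem \cite{Green}, whether that property alone forces $|E_\eps|\le C\eps^{1/2}$. Katz \cite{Katz} proved that it does if one also bounds the unsigned areas of possibly self-crossing hexagons with corners in the set. For sublevel sets, \eqref{Mixed} gives no such bound directly. To our knowledge, \eqref{CCWbound} has remained the best estimate under \eqref{Mixed} alone. We do not solve the rectangle problem, since our proof also uses the monotonicity contained in \eqref{Mixed}. We do solve its analogue for positively oriented polygons, in Theorem \ref{Polygons}.

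Our starting point is the work of Dodson-Marzuola-Pausader-Spirn \cite{DMPS} on the Schr\"odinger group $e^{it\partial_x\partial_y}$, which shares with \eqref{Mixed} the symmetry $(x,y)\mapsto(\lambda x,y/\lambda)$. Their refined Strichartz inequality, related to one of Rogers-Vargas \cite{RV}, involves a sum over rectangles of equal area and arbitrary shape. They perform a Whitney decomposition in each variable separately, and sum the pieces by means of a power gain in the mismatch between aspect ratios. We use this idea twice, to sum over scales in Section \ref{SecScales} and to pass from sets to functions in Section \ref{SecMain}. The second step is also close to Christ's use of trilinear inequalities to strengthen restricted weak type bounds \cite{Christ}; see Stovall \cite{Stovall} for a related argument on the saddle.

The main difficulty is that a sublevel set has no given diagonal from which to start a Whitney decomposition. We therefore give each row and each column its own center and base scale, chosen by a stopping time. Skewed pieces then contribute a geometric series. For nearly square pieces, the rectangle condition by itself yields no decay, and these are responsible for the logarithm in \eqref{CCWbound}. However, a piece far above the base scale has evenly distributed rows or columns. For such a piece we gain a power from the fact that the graphs of two functions $u(\cdot,y)$, $u(\cdot,y')$ cross at most once. The argument is modeled on the cell decomposition proof of the Szemer\'edi-Trotter theorem \cite{ST,CEGSW}; a discrete relative is the theorem of Pach-Tardos \cite{PT} on matrices without positive orthogonal cycles. Our proofs do not rely on any of the results just cited.

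In Section \ref{SecProps} we isolate the two properties of sublevel sets that we need and record two elementary lemmas. Section \ref{SecSingle} contains the gain at a single scale. In Section \ref{SecScales} we prove the main estimate, for sets with bounded rows and columns. In Section \ref{SecMain} we deduce \eqref{Main} and \eqref{MainRefined} and give the application to polygons.

\section{Properties of \eqref{Sublevel}}\label{SecProps}

All rectangles have sides parallel to the axes. Let $X,Y\subset\reals$ be bounded Borel sets, let $u:X\times Y\to\reals$ be a Borel function, and let $E=\{|u|\le1\}$. We call $E\subset X\times Y$ \emph{admissible} if
\begin{equation}\label{Mono}
u(x',y')-u(x,y')-u(x',y)+u(x,y)\ge0\qquad(x<x',\ y<y'),
\end{equation}
and
\begin{equation}\label{Rect}
\text{every rectangle with its four corners in $E$ has area at most $1$.}
\end{equation}
We set $Tf(y)=\int_X\mathbf{1}_E(x,y)f(x)\,dx$ and
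\begin{equation*}
K(E)=\Vert T\Vert_{L^2(X)\to L^2(Y)},\qquad\Theta(E)=\sup_R|R|^{-\frac12}|E\cap R|,
\end{equation*}
where $R$ runs over all rectangles. Testing on intervals gives $\Theta(E)\le K(E)$. The following operations preserve admissibility:
\begin{enumerate}
\item Translation: $(x,y)\mapsto(x+x_0,y+y_0)$.
\item Transposition: $(x,y)\mapsto(y,x)$.
\item Hyperbolic scaling: for any $\lambda>0$,
\begin{equation}\label{Scaling}
(x,y)\mapsto(\lambda x,\lambda^{-1}y).
\end{equation}
\item Restriction: for Borel sets $X'\subset X$ and $Y'\subset Y$, passing to the subset $E\cap(X'\times Y')$ of $X'\times Y'$.
\end{enumerate}
The first three preserve $K$ and $\Theta$, and the last does not increase them. In particular, each statement below also holds with $x$ and $y$ exchanged.

\subsection{Notations}

The \emph{columns} and \emph{rows} of $F\subset\reals^2$ are
\begin{equation*}
F_x=\{y:(x,y)\in F\},\qquad F^y=\{x:(x,y)\in F\}.
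\end{equation*}
Lebesgue measure in any dimension is written $|\cdot|$. Dyadic numbers are the integer powers of $2$, and dyadic intervals are half-open. If $B$ is an interval, $3B$ is the concentric interval of length $3|B|$. The constants $C$, $c$ and those implicit in $\lesssim$ are absolute.

\subsection{Some Preliminary Estimates}

Condition \eqref{Rect} says that
\begin{equation}\label{Common}
|E_x\cap E_{x'}|\le\diam(E_x\cap E_{x'})\le|x-x'|^{-1}.
\end{equation}
We will mostly use it through the next lemma.

\begin{lemma}\label{CS}
Let $F\subset X'\times Y'$ be a bounded Borel set, and divide the triples $(x,x',y)$ with $x,x'\in F^y$ into two Borel classes, called near and far. Assume that for each $(x,y)\in F$ the set of $x'$ giving a near triple has measure at most $\eta$, and that the far triples have measure $\Phi$. Then
\begin{equation*}
|F|\le\eta|Y'|+(|Y'|\Phi)^{\frac12}.
\end{equation*}
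\end{lemma}

\begin{proof}
By Cauchy-Schwarz, $|F|^2\le|Y'|\int|F^y|^2dy\le|Y'|(\eta|F|+\Phi)$.
\end{proof}

\begin{lemma}\label{Packing}
If all columns of $E$ have measure at most $M$, then for every interval $B$,
\begin{equation*}
\big|\{y:|E^y\cap3B|\ge M^{-2}\}\big|\le3M^3|B|.
\end{equation*}
\end{lemma}

\begin{proof}
Apply Chebyshev's inequality to $\int|E^y\cap3B|\,dy\le3M|B|$.
\end{proof}

\section{The estimate at a single scale}\label{SecSingle}

In this section we show that a part of an admissible set with evenly distributed rows is small. This is the only place where \eqref{Mono} is used.

\begin{proposition}\label{Single}
Let $E\subset X\times Y$ be admissible, with columns of measure at most $M$, where $M\ge2$. Let $X'\subset X$ and $Y'\subset Y$ each lie in an interval of length $D$, and let $M/D\le\rho\le1$ and $\Lambda\ge1$. Assume that the Borel set $F\subset E\cap(X'\times Y')$ satisfies
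\begin{equation}\label{Even}
|F^y\cap B|\le\Lambda|B|/D
\end{equation}
for all $y$ and all intervals $B$ with $|B|\ge\rho D$. Then
\begin{equation*}
|F|\lesssim\Lambda\rho^{\frac1{44}}\big(|X'|+|Y'|\big).
\end{equation*}
\end{proposition}

Condition \eqref{Rect} would not suffice here. For a prime $p$, consider the points of $[0,p)^2$ such that $\lfloor px\rfloor+\lfloor py\rfloor\equiv\lfloor x\rfloor\lfloor y\rfloor$ modulo $p$. This set has measure $p$, and it satisfies \eqref{Rect} and \eqref{Even} with $D=p$, $\rho=2/p$ and $\Lambda=2$.

\begin{proof}[Proof of Proposition \ref{Single}]
Write $\rho=\sigma^{11}$. We will first show that
\begin{equation}\label{SingleD}
|F|\lesssim\Lambda\sigma D.
\end{equation}

We begin by removing the thick parts of the columns. Cover $Y'$ by consecutive half-open intervals $\omega$ of length $(\rho D)^{-1}\le1$ and of total length $O(D)$. Let
\begin{equation*}
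\beta=\sigma^{-7}D^{-1},\qquad X_\omega=\{x\in X':|F_x\cap\omega|>\beta\}.
\end{equation*}
The rows of $F$ have measure at most $\Lambda$, so $|X_\omega|\le\Lambda|\omega|/\beta$. Apply Lemma \ref{CS} to $F\cap(X_\omega\times\omega)$, calling a triple near if $|x-x'|\le\sigma D$. By \eqref{Even} and \eqref{Common}, we can take $\eta=2\Lambda\sigma$, and $\Phi\le|X_\omega|^2/(\sigma D)$. Hence
\begin{equation*}
|F\cap(X_\omega\times\omega)|\le2\Lambda\sigma|\omega|+\sigma^{-6}D^{-1}|X_\omega|\le3\Lambda\sigma|\omega|.
\end{equation*}
We delete all these sets from $F$, at a cost $O(\Lambda\sigma D)$. If $|x-x'|\ge\rho D$, then $F_x\cap F_{x'}$ meets at most two of the $\omega$, by \eqref{Common}. So we may now assume that
\begin{equation}\label{Thin}
|F_x\cap F_{x'}|\le2\beta\qquad\text{whenever }|x-x'|\ge\rho D.
\end{equation}

Next we order the functions $u(\cdot,y)$ by height. For $x\in X'$, write $y'\prec_xy$ if $u(x,y')<u(x,y)$, or if these values are equal and $y'<y$. This is a linear order on $Y'$. Define
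\begin{equation*}
h(x,y)=|\{y'\in Y':y'\prec_xy\}|,\qquad h_0(x)=|\{y'\in Y':u(x,y')<-1\}|.
\end{equation*}
These functions have three properties.
\begin{enumerate}
\item[(i)] For each $x$, the map $h(x,\cdot):Y'\to[0,|Y'|]$ preserves measure. Indeed, among $k+1$ independent uniform points of $Y'$, each is equally likely to be the last in the order. So $h(x,\cdot)/|Y'|$ has the moments $1/(k+1)$ of the uniform distribution.
\item[(ii)] For each $y$, the total variation of $h(\cdot,y)$ on $X'$ is at most $D$. Indeed, by \eqref{Mono}, the indicator of $y'\prec_xy$ is monotone in $x$ for each $y'$.
\item[(iii)] If $(x,y)\in F$, then $0\le h(x,y)-h_0(x)\le|E_x|\le\rho D$.
\end{enumerate}

Cover $X'$ by $O(\sigma^{-10})$ disjoint intervals $B$ of length $\sigma^{10}D$ that meet $X'$, and fix $x_B\in B\cap X'$. Delete from $F$ the points $(x,y)$ with $x\in B$ and $|h(x,y)-h(x_B,y)|>\sigma^9D$. By (ii), a given row loses points in at most $\sigma^{-9}$ of the intervals. By \eqref{Even}, the cost is again $O(\Lambda\sigma D)$.

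For integers $0\le l\le\sigma^{-9}$, let
\begin{equation*}
\begin{split}
X_{B,l}&=\{x\in B\cap X':l\sigma^9D\le h_0(x)<(l+1)\sigma^9D\},\\
Y_{B,l}&=\{y\in Y':(l-1)\sigma^9D\le h(x_B,y)\le(l+3)\sigma^9D\}.
\end{split}
\end{equation*}
The $O(\sigma^{-19})$ sets $X_{B,l}$ partition $X'$. By (iii), the cells $X_{B,l}\times Y_{B,l}$ cover what remains of $F$, and by (i), $|Y_{B,l}|\le4\sigma^9D$. Apply Lemma \ref{CS} in each cell, now calling a triple near if $|x-x'|<\rho D$. From \eqref{Even} and \eqref{Thin},
\begin{equation*}
\begin{split}
|F\cap(X_{B,l}\times Y_{B,l})|&\le2\Lambda\rho|Y_{B,l}|+(2\beta|Y_{B,l}|)^{\frac12}|X_{B,l}|\\
&\lesssim\Lambda\sigma^{20}D+\sigma|X_{B,l}|.
\end{split}
\end{equation*}
Summing over the cells proves \eqref{SingleD}.

We return to the original set $F$. If $|Y'|\ge\sigma^{3/4}D$, then \eqref{SingleD} gives $|F|\lesssim\Lambda\sigma^{1/4}|Y'|$. Otherwise we apply Lemma \ref{CS} to $F$, calling a triple near if $|x-x'|\le\sigma^{1/4}D$, and find
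\begin{equation*}
|F|\le2\Lambda\sigma^{\frac14}|Y'|+|X'|\Big(\frac{|Y'|}{\sigma^{1/4}D}\Big)^{\frac12}\le2\Lambda\sigma^{\frac14}\big(|X'|+|Y'|\big).
\end{equation*}
Since $\sigma^{1/4}=\rho^{1/44}$, the proposition follows.
\end{proof}

\section{Decomposition of sets with bounded rows and columns}\label{SecScales}

Throughout this section, $M\ge2$ and $E\subset X\times Y$ is an admissible set whose rows and columns all have measure at most $M$. We write $N=|X|+|Y|$, so that $|E|\le MN$.

\subsection{A refined sublevel set inequality}

Our goal is the following pair of estimates.

\begin{proposition}\label{Key}
For every Borel set $A\subset X$,
\begin{equation}\label{Key1}
\int_Y|E^y\cap A|\,|E^y|\,dy\lesssim|A|\log M+M^{-1}N.
\end{equation}
In addition, there is an absolute constant $C_1$ such that
\begin{equation}\label{Key2}
|E|\lesssim\big(M^{-1}+M^{C_1}\Theta(E)\big)N.
\end{equation}
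\end{proposition}

The left side of \eqref{Key1} equals $\int_A\int_X|E_x\cap E_{x'}|\,dx'dx$. By \eqref{Common}, each dyadic range of $|x-x'|$ contributes $O(|A|)$. The point is that, up to a small error, each $x$ uses only $O(\log M)$ of these ranges, however large the diameters of $X$ and $Y$ may be. We now identify them.

After a translation, $X,Y\subset[0,\infty)$. We say that a point $(x,y)\in E$ is
\begin{equation*}
\begin{split}
\text{\emph{horizontally $r$-dense} if}\quad&|E^y\cap[x-r,x+r]|\ge M^{-2},\\
\text{\emph{vertically $r$-dense} if}\quad&|E_x\cap[y-r,y+r]|\ge M^{-2}.
\end{split}
\end{equation*}
Both properties persist when $r$ increases. The \emph{base scale} $a(x)$ of the column $E_x$ is the least dyadic number $r$ for which some dyadic interval $J$ of length $r$ satisfies
\begin{equation}\label{Base}
\big|\{y\in E_x\cap J:(x,y)\text{ is horizontally $r$-dense}\}\big|\ge M^{-2}.
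\end{equation}
Necessarily $a(x)\ge M^{-2}$. Let $J(x)$ be the leftmost such interval of length $a(x)$, and let $L(x)$ be the corresponding set in \eqref{Base}. Exchanging the variables, we define the base scale $b(y)$ of the row $E^y$ and an interval $I(y)$ of length $b(y)$. These are countably valued Borel functions.

If no $r$ satisfies \eqref{Base}, then taking $r$ large shows that
\begin{equation*}
\big|\{y\in E_x:|E^y|\ge M^{-2}\}\big|<M^{-2}.
\end{equation*}
The rows of measure less than $M^{-2}$ contribute at most $M^{-2}|Y|$ to $|E|$. Hence the points of $E$ at which $a(x)$ or $b(y)$ is undefined have measure at most $2M^{-2}N$. Let $E'$ be the set of the remaining points.

We now make a Whitney decomposition of each column around $J(x)$, and independently of each row around $I(y)$. For $(x,y)\in E'$, let $s$ and $t$ be the least nonnegative integers such that
\begin{equation}\label{Whitney}
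\dist(y,J(x))\le H:=2^sa(x),\qquad\dist(x,I(y))\le W:=2^tb(y).
\end{equation}
Thus $s,t,H,W$ are functions of $(x,y)$. Since $L(x)\subset[y-2H,y+2H]$, the point $(x,y)$ is vertically $2H$-dense. If $s\ge1$, then $\dist(y,J(x))>H/2$.

Our first lemma says that a row is evenly distributed among the columns whose base is far from it.

\begin{lemma}\label{Uniform}
For every $y$, every $d>0$ and every interval $B$, the set
\begin{equation*}
Z=\{x\in E^y\cap B:a(x)\le|B|,\ \dist(y,J(x))\ge d\}
\end{equation*}
has measure at most $3M^5|B|/d$.
\end{lemma}

\begin{proof}
If $x\in Z$ and $y'\in L(x)$, then $x\in E^y\cap E^{y'}$, $|y-y'|\ge d$ and $|E^{y'}\cap3B|\ge M^{-2}$. By Fubini's theorem, Lemma \ref{Packing} and the transpose of \eqref{Common},
\begin{equation*}
M^{-2}|Z|\le\int_Z|L(x)|\,dx\le3M^3|B|\,d^{-1}.\qedhere
\end{equation*}
\end{proof}

Fix $\kappa=1/132$. We next discard the points whose vertical scale lies far below the base scale of their row.

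\begin{lemma}\label{Skewed}
The set $F=\{(x,y)\in E':b(y)\ge M^72^{\kappa s}H\}$ has measure $O(M^{-2}N)$.
\end{lemma}

\begin{proof}
We use Lemma \ref{CS}, calling a triple near if $|x-x'|\le b(y)/2$. Each $(x,y)\in F$ is vertically $b(y)/2$-dense. By the minimality of $b(y)$, every dyadic interval of length $b(y)/2$ meets $F^y$ in measure less than $M^{-2}$. So we can take $\eta=3M^{-2}$.

By symmetry, it suffices to count the far triples with $H(x',y)\le H(x,y)$. Fix $x$ and $s=s(x,y)$, and hence $H=2^sa(x)$. Then $y$ lies in the closed interval $B$ of length $3H$ concentric with $J(x)$. Since $(x',y)$ is vertically $2H$-dense, $|E_{x'}\cap3B|\ge M^{-2}$. The transpose of Lemma \ref{Packing} therefore confines $x'$ to a set of measure at most $9M^3H$. Also $|x-x'|>\frac12M^72^{\kappa s}H$, so \eqref{Common} gives
\begin{equation*}
\Phi\lesssim|X|\sum_{s\ge0}\frac{M^3}{M^72^{\kappa s}}\lesssim M^{-4}|X|.\qedhere
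\end{equation*}
\end{proof}

After removing this set and its analogue with the variables exchanged, we are left with the points of $E'$ at which
\begin{equation}\label{Balanced}
b(y)<M^72^{\kappa s}H,\qquad a(x)<M^72^{\kappa t}W.
\end{equation}
Let $E(n)$ be the set of these points with $\max\{s,t\}=n$.

\begin{lemma}\label{Decay}
For all $n\ge0$, we have $|E(n)|\lesssim M^{12}(n+1)^22^{-\kappa n}N$.
\end{lemma}

\begin{proof}
Since $|E|\le MN$, we may assume that $2^{\kappa n}\ge2M^7$. Then \eqref{Balanced} gives $4^{-n}\le a(x)/b(y)\le4^n$ on $E(n)$. By symmetry, we need only consider the points with $s=n$. Fix $0\le t\le n$ and dyadic numbers $a,b$ with $4^{-n}\le a/b\le4^n$. Put
\begin{equation*}
X_a=\{x:a(x)=a\},\qquad Y_b=\{y:b(y)=b\},
\end{equation*}
and let $F$ be the part of $E(n)\cap(X_a\times Y_b)$ with these values of $s$ and $t$. There are $n+1$ values of $t$, and each of $a,b$ is paired with at most $4n+1$ values of the other. It therefore suffices to prove that
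\begin{equation}\label{Piece}
|F|\lesssim M^{12}2^{-\kappa n}\big(|X_a|+|Y_b|\big).
\end{equation}
We may assume that $F$ is nonempty. Its rows lie in intervals of length $3W$ and its columns in intervals of length $3H$, where $W=2^tb$ and $H=2^na$. We distinguish three cases according to the aspect ratio.

\medskip

Suppose that $W\le2^{-2\kappa n}H$. Each row of $F$ lies in an interval of length $3\cdot2^{-2\kappa n}H\ge a$. Lemma \ref{Uniform} with $d=H/2$ gives $|F^y|\lesssim M^52^{-2\kappa n}$, which implies \eqref{Piece}.

\medskip

Suppose that $H\le2^{-2\kappa n}W$. By \eqref{Balanced},
\begin{equation*}
b<M^72^{\kappa n}H\le M^72^{-\kappa n}W\le W/2,
\end{equation*}
so $t\ge1$. Each column of $F$ lies in an interval of length $3M^72^{-\kappa n}W\ge b$. The transpose of Lemma \ref{Uniform} with $d=W/2$ gives $|F_x|\lesssim M^{12}2^{-\kappa n}$, which again implies \eqref{Piece}.

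\medskip

In the remaining case, $D=\max\{W,H\}\le2^{2\kappa n}H$. For each dyadic square $Q=Q_1\times Q_2$ of side $D$, let
\begin{equation*}
\begin{split}
X_Q&=\{x\in X_a\cap Q_1:\dist(J(x),Q_2)\le H\},\\
Y_Q&=\{y\in Y_b\cap Q_2:\dist(I(y),Q_1)\le W\}.
\end{split}
\end{equation*}
Then $F\cap Q\subset X_Q\times Y_Q$, and the families $(X_Q)$ and $(Y_Q)$ have bounded overlap. Put $\rho=M^3a/D$. We have $\rho D\ge M$, because $a\ge M^{-2}$, and $\rho\le M^32^{-n}\le1$. By Lemma \ref{Uniform} with $d=H/2$, the set $F\cap Q$ satisfies \eqref{Even} with $\Lambda=6M^52^{2\kappa n}$. Proposition \ref{Single} yields
\begin{equation*}
|F\cap Q|\lesssim M^62^{(2\kappa-\frac1{44})n}\big(|X_Q|+|Y_Q|\big).
\end{equation*}
Since $2\kappa-\frac1{44}=-\kappa$, summing over $Q$ gives \eqref{Piece}.
\end{proof}

We can now describe the bulk of $E$.

\begin{lemma}\label{Structure}
There exist $M\le P\le M^C$ and a Borel set $G\subset E'$ with $|E\setminus G|\lesssim M^{-2}N$ such that, for every $(x,y)\in G$,
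\begin{gather}
P^{-1}\le a(x)/b(y)\le P,\quad\diam G_x\le Pa(x),\quad\diam G^y\le Pb(y),\label{Upper}\\
\big|\{x'\in E^y:|x-x'|\le b(y)/P\}\big|<M^{-2}.\label{Lower}
\end{gather}
\end{lemma}

\begin{proof}
Let $G_0=\bigcup_{n\le n_0}E(n)$, where $n_0=\lceil C\log M\rceil$ with $C$ large. By Lemmas \ref{Skewed} and \ref{Decay}, $|E\setminus G_0|\lesssim M^{-2}N$. By \eqref{Whitney} and \eqref{Balanced}, $G_0$ satisfies \eqref{Upper} with $P_0=3M^74^{n_0}$ in place of $P$. Put $P=M^{10}P_0$ and $r(y)=b(y)/P$. Let $F$ be the set of $(x,y)\in G_0$ that are horizontally $r(y)$-dense, and let $G=G_0\setminus F$. It remains to bound $|F|$.

We use the transpose of Lemma \ref{CS}, calling $(x,y,y')$ near if $|y-y'|\le a(x)/2$. On $F$ we have $r(y)\le a(x)/2$. As in Lemma \ref{Skewed}, the minimality of $a(x)$ allows us to take $\eta=3M^{-2}$.

It suffices to count the far triples with $r(y')\le r(y)$. Fix $y$ and partition $\reals$ into intervals $B$ of length $r(y)$. Since $|E^y|\le M$, at most $3M^3$ of them satisfy $|E^y\cap3B|\ge M^{-2}$. The interval containing $x$ is one of these, and it also satisfies $|E^{y'}\cap3B|\ge M^{-2}$. By Lemma \ref{Packing}, $y'$ lies in a set of measure at most $9M^6r(y)$ that depends only on $y$. Moreover $|y-y'|>b(y)/(2P_0)$. The transpose of \eqref{Common} gives
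\begin{equation*}
\Phi\lesssim M^6P_0P^{-1}|Y|=M^{-4}|Y|,
\end{equation*}
and therefore $|F|\lesssim M^{-2}N$.
\end{proof}

\subsection{Proof of \eqref{Key1}}

We must bound the measure of the triples $(x,x',y)$ with $x\in A$ and $x,x'\in E^y$. Those for which $(x,y)$ or $(x',y)$ lies outside $G$ have measure at most $2M|E\setminus G|\lesssim M^{-1}N$. Among the others, those with $|x-x'|\le b(y)/P$ have measure at most $M^{-2}|G|\le M^{-1}N$, by \eqref{Lower}. The remaining triples satisfy
\begin{equation*}
P^{-2}a(x)\le|x-x'|\le P^2a(x),
\end{equation*}
by \eqref{Upper}. By \eqref{Common}, their measure is at most $8|A|\log P\lesssim|A|\log M$. \qed

\subsection{Proof of \eqref{Key2}}

Fix dyadic numbers $a,b$ with $P^{-1}\le a/b\le P$. Let $F=G\cap(X_a\times Y_b)$, with $X_a,Y_b$ as above, and tile the plane by squares $Q$ of side $D=P^2b$. This time let $X_Q$ and $Y_Q$ index the columns and rows of $F\cap Q$ that have positive measure. Then $F\cap Q\subset X_Q\times Y_Q$ up to a null set, and both families have bounded overlap by \eqref{Upper}.

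If $|Y_Q|\ge M^{-4}P^{-3}D$, then
\begin{equation*}
|F\cap Q|\le\Theta(E)D\le M^4P^3\Theta(E)|Y_Q|.
\end{equation*}
Otherwise we apply Lemma \ref{CS}, calling a triple near if $|x-x'|\le b/P=D/P^3$. By \eqref{Lower} and \eqref{Common},
\begin{equation*}
|F\cap Q|\le M^{-2}|Y_Q|+|X_Q|\big(P^3|Y_Q|/D\big)^{\frac12}\le M^{-2}\big(|X_Q|+|Y_Q|\big).
\end{equation*}
Summing over $Q$, $a$ and $b$, we get $|G|\lesssim(M^{-2}+M^4P^3\Theta(E))N\log M$. Together with the bound for $|E\setminus G|$, this gives \eqref{Key2}. \qed

\section{The Sublevel Set Estimate and Applications}\label{SecMain}

We now remove the assumption on rows and columns. The level sets of a maximizing pair for $T$ cut $E$ into pieces whose rows and columns, after a hyperbolic scaling, have measure at most $2K(E)$. Proposition \ref{Key} bounds each piece, and it also shows that pieces requiring very different scalings are almost orthogonal. This bounds $K(E)$ in terms of its own logarithm.

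\begin{theorem}\label{MainThm}
There are absolute constants $C,c>0$ such that every admissible set $E$ satisfies
\begin{equation*}
K(E)\le C\qquad\text{and}\qquad K(E)\le C\,\Theta(E)^c.
\end{equation*}
Consequently, \eqref{Main} and \eqref{MainRefined} hold for all intervals $I,J$, all $u\in C^2(I\times J)$ satisfying \eqref{Mixed}, and all $\eps>0$.
\end{theorem}

\begin{proof}
Write $K=K(E)$ and assume that $K>0$. Let $\Omega$ be the least constant such that
\begin{equation*}
|\widetilde E|\le\Omega\big(|\widetilde X|+|\widetilde Y|\big)
\end{equation*}
whenever $\widetilde E\subset\widetilde X\times\widetilde Y$ is obtained from $E$ by restriction and hyperbolic scaling and has rows and columns of measure at most $2K$. We claim that
\begin{equation}\label{Claim}
K\lesssim\Omega\log^3(2+K^{-1}).
\end{equation}

Since $X$ and $Y$ are bounded, $T$ is a Hilbert-Schmidt operator, and its kernel is nonnegative. So there are $f,g\ge0$ of unit $L^2$ norm with $Tf=Kg$ and $T^*g=Kf$. Restricting $X$ and $Y$, we may assume that $f$ and $g$ are positive Borel functions and that these identities hold everywhere. The probability measure
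\begin{equation*}
d\PP=K^{-1}f(x)g(y)\mathbf{1}_E(x,y)\,dx\,dy
\end{equation*}
has marginal densities $f^2$ and $g^2$. For integers $i,j$, let
\begin{equation*}
X_i=\{2^i\le f<2^{i+1}\},\qquad Y_j=\{2^j\le g<2^{j+1}\}.
\end{equation*}
The two identities imply that
\begin{equation}\label{Sections}
|E^y\cap X_i|\le2K2^{j-i}\quad(y\in Y_j),\qquad|E_x\cap Y_j|\le2K2^{i-j}\quad(x\in X_i).
\end{equation}

For $(x,y)\in X_i\times Y_j$, consider the conditional probabilities
\begin{equation*}
\PP(Y_j\,|\,x)=\frac1{Kf(x)}\int_{E_x\cap Y_j}g,\qquad\PP(X_i\,|\,y)=\frac1{Kg(y)}\int_{E^y\cap X_i}f.
\end{equation*}
For dyadic $\theta\le1$, let $E[\theta]$ be the part of $E$ where the smaller of the two lies in $(\theta/2,\theta]$. Then $\sum_\theta\PP(E[\theta])=1$. Fix $\theta$ and put
\begin{gather*}
X_{i,j}=\{x\in X_i:\PP(Y_j\,|\,x)>\theta/2\},\qquad Y_{i,j}=\{y\in Y_j:\PP(X_i\,|\,y)>\theta/2\},\\
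m_{i,j}=4^i|X_{i,j}|+4^j|Y_{i,j}|.
\end{gather*}
The sets $X_{i,j}\times Y_{i,j}$ cover $E[\theta]$. Each $x$ lies in at most $2/\theta$ of the $X_{i,j}$, and similarly for $y$, so
\begin{equation}\label{Masses}
\sum_{i,j}m_{i,j}\le4\theta^{-1}.
\end{equation}

We estimate $\PP(E[\theta])$ in two ways. First, apply \eqref{Scaling} with $\lambda=2^{i-j}$ to $E\cap(X_{i,j}\times Y_{i,j})$. By \eqref{Sections} and the definition of $\Omega$,
\begin{equation*}
2^{i+j}|E\cap(X_{i,j}\times Y_{i,j})|\le\Omega m_{i,j}.
\end{equation*}
Summing with \eqref{Masses}, we obtain
\begin{equation}\label{First}
\PP(E[\theta])\lesssim\frac{\Omega}{K\theta}.
\end{equation}

For the second estimate, let $n\ge1$ and
\begin{equation*}
\tau_{i,j,n}=\int_{Y_{i,j}}|E^y\cap X_{i+n,j}|\,|E^y\cap X_{i,j}|\,dy.
\end{equation*}
Restrict $E$ to $(X_{i,j}\cup X_{i+n,j})\times Y_{i,j}$ and apply the same scaling. By \eqref{Sections}, the rows and columns then have measure at most $M=4^{n+1}(K+1)$. Inequality \eqref{Key1}, with $A$ the image of $X_{i+n,j}$, gives
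\begin{equation*}
\tau_{i,j,n}\lesssim|X_{i+n,j}|\log M+M^{-1}\big(|X_{i,j}|+4^{j-i}|Y_{i,j}|\big).
\end{equation*}
Thus two aspect ratios that are $n$ steps apart interact weakly:
\begin{equation}\label{OffDiagonal}
2^{2i+n}\tau_{i,j,n}\lesssim2^{-n}\big(n+\log(2+K)\big)\big(m_{i+n,j}+m_{i,j}\big).
\end{equation}

Let $F$ be the part of $E[\theta]$ where $\PP(X_i\,|\,y)\le\theta$. Sample $(x,y)$ from $\PP$, and let $x'$ be a conditionally independent copy of $x$ given $y$. The triple has density
\begin{equation*}
K^{-2}f(x)f(x')\mathbf{1}_E(x,y)\mathbf{1}_E(x',y).
\end{equation*}
By Cauchy-Schwarz, the event $x,x'\in F^y$ has probability at least $\PP(F)^2$. Write $x\in X_i$ and $x'\in X_{i'}$, and let $n_1\ge1$ be an integer. Given $y$, each set $F^y\cap X_{i'}$ has conditional probability at most $\theta$. So the part of the event with $|i-i'|\le n_1$ has probability at most $(2n_1+1)\theta\,\PP(F)$. By \eqref{OffDiagonal} and \eqref{Masses}, the rest has probability
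\begin{equation*}
\lesssim K^{-2}\sum_{n>n_1}\sum_{i,j}2^{2i+n}\tau_{i,j,n}\lesssim(1+K^{-2})2^{-n_1/2}\theta^{-1}.
\end{equation*}
This is at most $\theta^2$ for some $n_1\lesssim\log((2+K^{-1})/\theta)$, and then $\PP(F)\lesssim n_1\theta$. The transposed argument applies to the part of $E[\theta]$ where $\PP(Y_j\,|\,x)\le\theta$. Hence
\begin{equation}\label{Second}
\PP(E[\theta])\lesssim\theta\log\frac{2+K^{-1}}{\theta}.
\end{equation}

Take the geometric mean of \eqref{First} and \eqref{Second} with weights $\frac14$ and $\frac34$. The result contains the factor $\theta^{1/2}$, so we can sum over $\theta$ to find
\begin{equation*}
1\lesssim(\Omega/K)^{\frac14}\log^{\frac34}(2+K^{-1}).
\end{equation*}
This is \eqref{Claim}.

\medskip

By Cauchy-Schwarz and \eqref{Key1}, applied to $\widetilde E$ with $A=\widetilde X$ and $M=2K+2$, we have $\Omega\lesssim\log^{1/2}(2+K)$. If $K\ge1$, then \eqref{Claim} becomes $K\lesssim\log^{1/2}(2+K)$. Therefore $K\le C_0$ for an absolute constant $C_0$.

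For the refined bound we may assume that $0<\Theta=\Theta(E)\le1$. Put $\gamma=1/(C_1+1)$ and apply \eqref{Key2} to $\widetilde E$ with $M=(2C_0+2)\Theta^{-\gamma}$. This gives $\Omega\lesssim\Theta^\gamma$. Since $K\le C_0$, it follows from \eqref{Claim} that
\begin{equation*}
K^2\lesssim K\log^{-3}(2+K^{-1})\lesssim\Theta^\gamma,
\end{equation*}
and we can take $c=\gamma/2$.

\medskip

Finally, let $u$ satisfy \eqref{Mixed}. By monotone convergence, we may assume that $I$ and $J$ are bounded. Integrating \eqref{Mixed} shows that the left side of \eqref{Mono} is at least $(x'-x)(y'-y)$. So \eqref{Mono} holds, and every rectangle with its corners in $E_\eps$ has area at most $4\eps$. Thus the image of $E_\eps=\{|u/\eps|\le1\}$ under $(x,y)\mapsto(x/(4\eps),y)$ is admissible. This map multiplies both $K$ and $\Theta$ by $(4\eps)^{-1/2}$, which gives the operator bounds in \eqref{Main} and \eqref{MainRefined}. The bound for the measure follows from $|E_\eps|=\langle S_\eps\mathbf{1}_I,\mathbf{1}_J\rangle$.
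\end{proof}

\subsection{Polygons with corners in a given set}

The rectangle problem asks whether every open subset of the unit square of measure $\alpha$ contains the corners of a rectangle of area $\gtrsim\alpha^2$. The argument behind \eqref{CCWbound} gives $\alpha^2/\log(2/\alpha)$. By duality, Theorem \ref{MainThm} gives the conjectured order for a wider class of figures.

A \emph{positive polygon} is a nonzero, nonnegative function $\varphi$ which is a finite integer combination of indicator functions of rectangles, considered up to null sets. It is the winding number of a finite system of closed paths with sides parallel to the axes. Its area is $\int\varphi$. Its corners are the atoms of the measure $\partial_x\partial_y\varphi$, whose total variation $\Vert\partial_x\partial_y\varphi\Vert$ counts them with multiplicity.

\begin{theorem}\label{Polygons}
Every nonempty open set $U\subset(0,1)^2$ contains all the corners of a positive polygon $\varphi$ such that
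\begin{equation*}
\int\varphi\,dx\,dy\gtrsim|U|^2\,\Vert\partial_x\partial_y\varphi\Vert.
\end{equation*}
\end{theorem}

\begin{proof}
Divide $[0,1)^2$ into $n^2$ equal half-open squares. Let $\Gamma$ be the grid of their centers, and let $\Gamma_U$ consist of the centers of the squares contained in $U$. For large $n$, these squares have total measure at least $|U|/2$.

Let $\delta\ge0$ be least such that some $v:\Gamma\to\reals$ satisfies $|v|\le\delta$ on $\Gamma_U$ and has mixed difference at least $n^{-2}$ across each cell of $\Gamma$. This linear program is feasible, as $v=xy$ shows. Extend an optimal $v$ by making it constant on each square. The extension satisfies \eqref{Mono}. With $\delta'=\delta+1/n$, every rectangle with its corners in $\{|v|\le\delta'\}$ has area at most $4\delta'+3/n\le7\delta'$, as one sees by moving the corners to the centers of their squares. After a dilation in $x$, Theorem \ref{MainThm} gives $|U|^2\lesssim\delta'$. Hence $\delta\gtrsim|U|^2$ when $n$ is large.

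By linear programming duality and summation by parts, $\delta$ is the maximum of $\int\varphi$ over the nonnegative combinations $\varphi$ of indicators of cells of $\Gamma$ for which $\partial_x\partial_y\varphi$ is supported in $\Gamma_U$ and $\Vert\partial_x\partial_y\varphi\Vert\le1$. The program has rational coefficients, so it has a rational maximizer. Clearing denominators gives the required polygon.
\end{proof}

\end{document}
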